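\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{Blow-up for the Cubic Hyperbolic NLS with Smooth Quasi-Periodic Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cubic hyperbolic nonlinear Schr\"odinger equation in the plane has solutions which become unbounded in finite time, although their initial data are small, quasi-periodic, and bounded together with all derivatives. Every blow-up rate $(T^*-t)^{-\theta}$ with $1/2<\theta<1$ occurs. The solutions consist of an infinite sequence of wave collisions. Each collision amplifies exponentially small seeds into the waves that take part in the next one.
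\end{abstract}

\maketitle

\section{Introduction}

The envelope of a train of gravity waves on deep water is described by the cubic hyperbolic nonlinear Schr\"odinger equation $iu_t+u_{x_1x_1}-u_{x_2x_2}=\pm|u|^2u$, see \cite{Z}. In the null coordinates $x=(x_1+x_2)/2$, $y=(x_1-x_2)/2$ its Cauchy problem reads
\begin{equation}\label{eq:HNLS}
\begin{cases}
iu_t+u_{xy}=|u|^2u,\\
u(0)=u_0.
\end{cases}
\end{equation}
The sign of the nonlinearity plays no role, since $\bar u(t,x,-y)$ solves the equation with the other sign. The energy is indefinite, and it is a long-standing question whether a smooth solution can develop a singularity. We refer to the survey \cite{SW}. In this paper we answer the question for smooth data which do not decay, such as almost periodic wave fields.

Ghidaglia--Saut \cite{GS} proved local wellposedness in $L^2(\R^2)$ and global existence for small mass. On the square torus the equation is locally wellposed in $H^s$ for $s>1/2$ \cite{W}, and there is norm inflation at lower regularity \cite{ShW}. Small data are known to give global solutions on $\R\times\T$ \cite{DFZ} and on certain irrational tori \cite{LSW}. Special solutions of infinite mass were constructed by Kevrekidis--Nahmod--Zeng \cite{KNZ} and Correia--Figueira \cite{CF}. Some solutions of infinite mass do blow up, for instance
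\[
u=\frac{1}{1-t}\exp\Big(-i\,\frac{1+xy}{1-t}\Big).
\]
However, the gradient of this solution is unbounded already at $t=0$, and the singularity is caused by linear focusing, as in \cite{BPSS}. For data with bounded derivatives the linear flow cannot blow up. Such data are covered by the local theories in modulation spaces \cite{BO} and in algebras of almost periodic functions \cite{O}. In one dimension, global results for the cubic equation without decay were recently obtained in \cite{K,KWXZ}.

For \eqref{eq:HNLS} global existence fails. Our main result (see Theorem \ref{thm:main}) says: \emph{There are arbitrarily small quasi-periodic data with three basic frequencies, bounded together with all derivatives, for which the solution of \eqref{eq:HNLS} becomes unbounded in finite time.} In particular, \eqref{eq:HNLS} is not globally wellposed in $M^s_{\infty,1}(\R^2)$ for any $s\geq0$. To our knowledge these are the first singular solutions of \eqref{eq:HNLS} with data in $C_b^\infty(\R^2)$. The construction needs arbitrarily small nonzero frequencies in $y$. It says nothing about data of finite mass or doubly periodic data.

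The mechanism is the following. A wave $f(x)e^{i\eta y}$ travels in $x$ with speed $\eta$ and does not disperse. Two wave trains of amplitude one and length $g\gg1$ which pass through each other amplify resonant waves in a very thin strip by a factor of order at least $e^{2g}$. Because the strip is thin, the trains are hardly depleted, and a suitable phase modulation drives the thin waves to a large amplitude $L$. We place two such strips so that they collide right afterwards. After rescaling we are back in the initial situation, with $g$ replaced by $Dg$. The durations of the collisions are summable if $L^2>D$. If $D$ is large, the seeds needed for each collision are small enough to be supplied by smooth initial data.

Several ingredients come from elsewhere. Keeping a parametrically driven oscillator in resonance by a chirp is known as parametric autoresonance \cite{KM}. Each collision is described by multiphase weakly nonlinear geometric optics, for which we refer to Carles--Dumas--Sparber \cite{CDS1,CDS2}. Chains of resonant quadruples were used in \cite{CKSTT} to prove growth of Sobolev norms. Blow-up through a mechanism which reproduces itself at smaller scales appears in Tao \cite{T}, and blow-up through the successive amplification of small layers appears in C\'ordoba--Mart\'inez-Zoroa \cite{CM}. Solving backwards from the singular time goes back to Merle \cite{M}. The proof of Theorem \ref{thm:main} does not rely on results from these papers.

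Section \ref{sec:spaces} introduces the function spaces and a stability lemma. In Section \ref{sec:collisions} we choose the frequencies and envelopes of one collision. In Section \ref{sec:optics} we solve the equation during one collision up to an exponentially small error and show that the outcome is a new collision. The collisions are glued together in Section \ref{sec:blowup}.

\section{Almost Periodic Function Spaces}\label{sec:spaces}

Fix a subgroup $\Gamma\subset\R$ and a period $P>0$.

\begin{definition}
The space $X^0$ consists of the functions $u=\sum_{\eta\in\Gamma}u_\eta(x)e^{i\eta y}$ with $u_\eta$ continuous and $P$-periodic and
\[
\|u\|=\sum_{\eta}\|u_\eta\|_{L^\infty}<\infty.
\]
The space $X^m$ consists of the functions whose derivatives up to order $m$ lie in $X^0$. For $\lambda>0$ we equip it with the norm
\[
\|u\|_{m,\lambda}=\sum_{|\beta|\leq m}\frac{\lambda^{|\beta|}}{\beta!}\|\partial_{x,y}^\beta u\|.
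\]
We put $X^\infty=\bigcap_mX^m\subset C_b^\infty(\R^2)$.
\end{definition}

If $\Gamma=\Z+\omega\Z$ with $\omega$ irrational, these functions are quasi-periodic with three basic frequencies. Taking mean values in $y$ shows that
\begin{equation}\label{eq:sup}
\sup_\eta\|u_\eta\|_{L^\infty}\leq\|u\|_{L^\infty}\leq\|u\|.
\end{equation}
The norms increase with $\lambda$ and are invariant under complex conjugation. By the Leibniz rule, $\|uv\|_{m,\lambda}\leq\|u\|_{m,\lambda}\|v\|_{m,\lambda}$. The linear flow maps $u_\eta(x)$ to $u_\eta(x-\eta t)$, so it is a strongly continuous group of isometries. Picard iteration therefore gives local wellposedness of \eqref{eq:HNLS} in each $X^m$.

We call $iU_t+U_{xy}-|U|^2U$ the \emph{residual} of $U$.

\begin{lemma}\label{lem:stability}
Let $U:[0,t_1]\to X^m$ be right-continuous with finitely many jumps, and let its residual between the jumps be $R\in L^1([0,t_1],X^m)$. Let $\nu$ be the measure $\|R\|_{m,\lambda}\,dt$, plus a point mass at each jump equal to the norm of the jump. Put
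\[
K(t)=3\int_0^t\big(\|U(s)\|_{m,\lambda}+1\big)^2\,ds .
\]
If $\int_{(0,t_1]}e^K\,d\nu<1$, then the solution with $u(t_1)=U(t_1)$ exists on $[0,t_1]$ and
\[
\|u(t)-U(t)\|_{m,\lambda}\leq\int_{(t,t_1]}e^{K}\,d\nu .
\]
\end{lemma}

\begin{proof}
As long as $h=\|u-U\|_{m,\lambda}\leq1$, Duhamel's formula gives
\[
h(t)\leq\nu((t,t_1])+\int_t^{t_1}K'(s)h(s)\,ds .
\]
The claim follows from Gronwall's inequality and a continuity argument.
\end{proof}

We will also use two symmetries. If $u$ is a solution, then so are
\[
e^{i(\xi x+\eta y-\xi\eta t)}u(t,x-\eta t,y-\xi t)\qquad\text{and}\qquad a\,u(a^2t,bx,a^2y/b)
\]
for $\xi,\eta\in\R$ and $a,b>0$.

\section{Collisions}\label{sec:collisions}

In this and the next section $x$ ranges over $\R$. We fix an integer $D\geq10^4$ and a number $L\geq2D$. A \emph{parameter set} consists of an integer $N\geq1$, a large number $g$, and positive numbers
\begin{equation}\label{eq:parameters}
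\eps\leq e^{-g/(DN)},\qquad\mu\leq\eps^3,\qquad\mu'\leq\mu^3,\qquad\mu''\leq(\mu')^3 .
\end{equation}
We put $T=g+1$. Constants $C$ depend only on $D$, $L$, $N$ and on the number of derivatives being estimated. For functions of $(t,x)$ we write
\[
f=O(h)\quad\text{if}\quad|(\mu\partial_{t,x})^\beta f|\leq Cg^Ch\quad\text{for every }\beta .
\]
All statements are made for $g\geq g_*(N)$. Here $g_*$ is a nondecreasing function, depending on $D$ and $L$, which we enlarge finitely many times. Note that $Cg^C\eps\to0$ as $g\to\infty$ for fixed $N$.

\subsection{Frequencies}

A \emph{frequency} is a vector $k=(\xi_k,\eta_k,\tau_k)\in\R^3$. We write
\[
e_k=e^{i(\xi_kx+\eta_ky-\tau_kt)},\qquad d(k)=\tau_k-\xi_k\eta_k .
\]
A \emph{pair} consists of two frequencies $c\pm h$ with $d(c\pm h)=0$. It is determined by the first two components of $c$ and $h$, and
\begin{equation}\label{eq:pair}
d(c+\alpha h)=(1-\alpha^2)\xi_h\eta_h\qquad(\alpha\in\R).
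\end{equation}

\begin{definition}\label{def:frequencies}
Two pairs $a_\pm$ and $b_\pm$ are \emph{admissible} if their first two components are
\[
(\zeta\pm\xi_2,\,1\pm\eta_2)\qquad\text{and}\qquad(-\zeta\pm\xi_1,\,-1\pm\eta_1)
\]
respectively, where $\eta_1\in[\mu,2\mu]$, $\eta_2\in[\mu',2\mu']$, and for some $\kappa$,
\[
\xi_1\eta_1,\ \xi_2\eta_2\in[\kappa/2,2\kappa],\qquad|\zeta|\leq\kappa,\qquad(\eps\mu)^{-1}\leq\kappa\leq\mu^{-2}.
\]
\end{definition}

Given admissible pairs, put $c_\pm=(a_++b_\pm)/2$. By \eqref{eq:pair},
\begin{equation}\label{eq:dc}
d(c_\pm)=\Big(\zeta+\frac{\xi_2\mp\xi_1}2\Big)\Big(1+\frac{\eta_2\mp\eta_1}2\Big),\qquad\Big|d(c_\pm)-\frac{\xi_2}2\Big|\leq C\mu\xi_2 .
\end{equation}
Choose any $\eta_3,\eta_4$ with
\begin{equation}\label{eq:neweta}
2\eta_3/\eta_1\in[\mu',2\mu'],\qquad2\eta_4/\eta_1\in[\mu'',2\mu''],
\end{equation}
and put $\xi_3=d(c_-)/\eta_3$ and $\xi_4=d(c_+)/\eta_4$. By \eqref{eq:pair} there are pairs $b'_\pm=c_-\pm h_3$ and $a'_\pm=c_+\pm h_4$ such that the first two components of $h_i$ are $(\xi_i,\eta_i)$. Thus
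\begin{equation}\label{eq:resonances}
a'_++a'_-=a_++b_+,\qquad b'_++b'_-=a_++b_- .
\end{equation}
We call $a_\pm,b_\pm$ the \emph{old carriers} and $a'_\pm,b'_\pm$ the \emph{new carriers}. A \emph{combination} of carriers is a linear combination with integer coefficients of sum one. Its \emph{length} is the sum of the absolute values of the coefficients. Let $\Lambda$ be the set of combinations of length at most $g$. An element of $\Lambda$ is \emph{old} if it is a combination of old carriers, and \emph{new} otherwise.

\begin{lemma}\label{lem:nonresonance}
The following hold.
\begin{enumerate}
\item Different elements $k$ of $\Lambda$ have different $\eta_k$.
\item If $k\in\Lambda$ is not a carrier, then $|d(k)|\geq\kappa$.
\item The only nontrivial relations $k_1+k_2=k_3+k_4$ between carriers are \eqref{eq:resonances}.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a_\pm=o+h_0\pm h_2$ and $b_\pm=o-h_0\pm h_1$, so that $c_\pm=o+(h_2\pm h_1)/2$. We use the conventions $\xi_0=\kappa$ and $\eta_0=1$. Then $|h_i|\leq C\xi_i$, and the second component of $h_i$ is $\eta_i$. Up to constant factors,
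\[
(\eta_1,\eta_2,\eta_3,\eta_4)\sim(\mu,\mu',\mu\mu',\mu\mu''),\qquad
(\xi_1,\xi_2,\xi_3,\xi_4)\sim\Big(\frac\kappa{\eta_1},\frac\kappa{\eta_2},\frac{\xi_2}{\eta_3},\frac{\xi_2}{\eta_4}\Big).
\]
Together with \eqref{eq:parameters} this gives
\begin{equation}\label{eq:lacunary}
\eta_i\leq C\mu\eta_{i-1},\qquad\xi_{i-1}\leq C\mu\,\xi_i\eta_{i-1}\qquad(1\leq i\leq4).
\end{equation}
Every $k\in\Lambda$ has the form $o+\sum_{i=0}^4\alpha_ih_i$ with $\alpha_i\in\frac12\Z$, $|\alpha_i|\leq g$ and $\alpha_3,\alpha_4\in\Z$. By the first inequality in \eqref{eq:lacunary}, $\eta_k$ determines the $\alpha_i$. This proves (1), and comparing coefficients proves (3).

If $\alpha_3=\alpha_4=0$, then $k$ is old by \eqref{eq:resonances}, and $\alpha_1,\alpha_2$ are integers with odd sum. So in all cases the last nonzero coefficient $\alpha=\alpha_i$ has $i\geq1$ and is an integer. Write $k=c+\alpha h_i+l$, where $c$ is the midpoint of the pair belonging to $h_i$, and $l$ is a half-integer linear combination of $h_0,\dots,h_{i-1}$.

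If $l=0$ and $k$ is not a carrier, then $|d(k)|\geq3\xi_i\eta_i\geq\kappa$ by \eqref{eq:pair}. If $l\neq0$, then $|\eta_l|\geq\eta_{i-1}/4$ and
\[
d(k)=-\alpha\xi_i\eta_l+(1-\alpha^2)\xi_i\eta_i+(\tau_l-\xi_l\eta_k-\xi_c\eta_l).
\]
The last bracket is at most $Cg^2\xi_{i-1}$ in modulus. Hence \eqref{eq:lacunary} gives
\[
|d(k)|\geq\xi_i\eta_{i-1}\big(\tfrac14-Cg^2\mu\big)\geq\kappa. \qedhere
\]
\end{proof}

\subsection{Envelopes}

To leading order, the envelopes of the four old carriers solve a system
\begin{equation}\label{eq:free}
i(\partial_t+v_k\partial_x)F_k=\Phi_kF_k,\qquad\Phi_k=2\sum_l|F_l|^2-|F_k|^2,\qquad F_k(0)=f_k .
\end{equation}
This system is explicitly solvable, since $|F_k(t,x)|=|f_k(x-v_kt)|$ and
\begin{equation}\label{eq:explicit}
F_k(t,x)=f_k(x-v_kt)\exp\Big(-i\int_0^t\Phi_k\big(s,x-v_k(t-s)\big)\,ds\Big).
\end{equation}
From now on $F_k$ denotes the solution with $v_{a_\pm}=1$ and $v_{b_\pm}=-1$. We put
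\[
\rho(t)=\sum_k|F_k(t,0)|^2,\qquad p_\pm(t)=2F_{a_+}(t,0)F_{b_\pm}(t,0).
\]
The two new pairs will be governed by the ordinary differential equations
\begin{equation}\label{eq:ode}
i\dot z=(3|z|^2+2\rho)z+p_\pm\bar z .
\end{equation}
Along every solution we have $\big|\frac{d}{dt}|z|\big|\leq|p_\pm||z|$.

Fix cutoffs $\chi_g,\tilde\chi_g$ with values in $[0,1]$ and derivatives bounded independently of $g$. We require that $\chi_g=1$ on $[2,g-1]$ and that $\chi_g$ is supported in the $10^{-3}$-neighborhood of this interval. We require that $\tilde\chi_g=1$ on $\supp\chi_g$ and that $\tilde\chi_g$ is supported in $[1,g]$. Let $\phi$ be a Schwartz function with integral one and all higher moments zero, and define
\[
\mathcal Sf=\tilde\chi_g\cdot\big(\mu^{-1/2}\phi(\mu^{-1/2}\,\cdot)*f\big).
\]
There are absolute constants $c_n$ such that $\|\partial^n\mathcal Sf\|_{L^\infty}\leq c_n\mu^{-n/2}$ whenever $|f|\leq2$. If $\supp f\subset\supp\chi_g$, Taylor's formula gives
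\begin{equation}\label{eq:smoothing}
\|\mathcal Sf-f\|_{C^n}\leq C_{n,M}\,\mu^{M/2}\|f\|_{C^{n+M}}\qquad\text{for all }n,M.
\end{equation}
Envelopes of the pair $a_\pm$ live on the negative half-line. We apply $\mathcal S$ to them after reflection, and then reflect back.

\begin{definition}\label{def:envelopes}
Smooth envelopes $f_{a_\pm},f_{b_\pm}$ are \emph{admissible} if:
\begin{enumerate}
\item[(A1)] The functions $f_{a_\pm}(-\,\cdot)$ and $f_{b_\pm}$ are supported in $[1,g]$. Their moduli are at most $2$ everywhere and at least $1$ on $[2,g-1]$.
\item[(A2)] We have $\|\partial^nf_k\|_{L^\infty}\leq c_n\mu^{-n/2}$ for all $n$.
\item[(A3)] For each sign, \eqref{eq:ode} has a solution $z_\pm$ with
\[
|z_\pm(T)|\geq1.4L,\qquad|z_\pm(0)|\exp\int_0^T|p_\pm|\,dt\leq1.6L .
\]
\end{enumerate}
A \emph{collision} consists of a parameter set, admissible pairs and admissible envelopes.
\end{definition}

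Condition (A3) says that one orbit grows at almost the maximal rate all the way up to size $L$. The next lemma arranges this by a phase modulation.

\begin{lemma}\label{lem:chirp}
Let $A,B$ be continuous functions which are supported in $\supp\chi_g$ and bounded by $1.6$. Assume that on $[2,g-1]$ each of them equals a constant of modulus at least $1.4$. Then there is a real $\varphi\in C^\infty([1,g])$, with $|\varphi^{(n)}|\leq C$ for $n\geq1$, which has the following property. Suppose that the $f_k$ have supports as in \textup{(A1)} and, up to constant factors of modulus one,
\[
|f_{a_\pm}(-x)-e^{\pm i\varphi(x)}A(x)|\leq g^{-3},\qquad|f_{b_\pm}(x)-B(x)|\leq g^{-3}.
\]
Then \textup{(A1)} and \textup{(A3)} hold.
\end{lemma}

\begin{proof}
Condition (A1) is clear. Constant factors of modulus one only rotate $p_\pm$, which is compensated by rotating $z_\pm$. So we may ignore them.

Assume first that both differences vanish. Then $p_+=p_-=:p$. On $[2,g-1]$ the function $\rho$ is constant, and \eqref{eq:explicit} gives
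\[
p(t)=2e^{i\varphi(t)}A(t)B(t)\exp\Big(-3it\big(|A(t)|^2+|B(t)|^2\big)-2i\int_0^t\big(|A|^2+|B|^2\big)\Big).
\]
Thus $p=\ell e^{i(\varphi+\vartheta_0+\vartheta_1t)}$ on this interval. The constants $\ell\in[3,6]$, $\vartheta_0$ and $|\vartheta_1|\leq C$ do not depend on $\varphi$. With the constant value of $\rho$, define on $[1,g]$
\[
r(t)=1.5Le^{\ell(t-g+1)},\qquad\dot\psi=3r^2+2\rho,\qquad\varphi=\frac\pi2-2\psi-\vartheta_0-\vartheta_1t .
\]
The derivatives of $\varphi$ are bounded. On $[2,g-1]$ we have $p=i\ell e^{-2i\psi}$, so $z=re^{-i\psi}$ solves \eqref{eq:ode} there. Continue $z$ as a solution to $[0,T]$. On each side of $[2,g-1]$ the integral of $|p|$ is at most $0.006$. Hence
\[
|z(T)|\geq1.45L,\qquad|z(0)|\exp\int_0^T|p|\,dt\leq1.55L .
\]

In the general case, \eqref{eq:explicit} shows that $\rho$ and $p_\pm$ differ from these functions by at most $Cg^{-2}$. Let $z_\pm$ solve \eqref{eq:ode} with $z_\pm(0)=z(0)$, and put $\gamma(t)=\exp(-\int_t^T|p|)$. Both $z$ and $z_\pm$ are bounded by $C\gamma$, and $\int_0^T\gamma^2\leq C$. Their difference $w$ satisfies
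\[
\frac d{dt}|w|\leq\big(|p|+C\gamma^2\big)|w|+Cg^{-2}\gamma .
\]
This gives $|w(T)|\leq C/g$. Since $\int_0^T|p_\pm|$ differs from $\int_0^T|p|$ by at most $C/g$, (A3) follows.
\end{proof}

\section{Approximate Solutions via Geometric Optics}\label{sec:optics}

Fix a collision and new carriers as above. The next collision will be described in the variables
\begin{equation}\label{eq:coordinates}
t'=L^2(t-T),\quad x'=\frac{2L^2}{\eta_1}\Big(x-\frac{\eta_2}2t\Big),\quad y'=\frac{\eta_1}2\Big(y-\frac{\xi_2}2t\Big),\quad u=Le_{k_*}u',
\end{equation}
where $k_*=(\xi_2/2,\eta_2/2,\xi_2\eta_2/4)$. This change of variables preserves the equation. To the pairs $a_\pm$, $b_\pm$, $a'_\pm$, $b'_\pm$ we attach, in this order, the strips $S_A$, $S_B$, $S_+$, $S_-$ given by
\begin{align*}
S_A&=\{0\leq t\leq3g,\ \tfrac78\leq t-x\leq g+\tfrac18\},\\
S_B&=\{0\leq t\leq3g,\ \tfrac78\leq t+x\leq g+\tfrac18\},\\
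S_\pm&=\{0\leq t\leq T,\ t'\mp x'\in\supp\chi_{Dg}\}.
\end{align*}
The strips $S_\pm$ move with speeds $v_\pm=(\eta_2\pm\eta_1)/2$ and lie in $\{|x|\leq C\mu g\}$. They are disjoint, because $\mp x'\geq1$ on $S_\pm$. For $t\leq1/2$ and for $t\geq T-1/2$ all four strips are disjoint. We call a function \emph{thin} if it is supported in $S_+\cup S_-$.

\subsection{The leading profile}

On $S_\pm$ define the weight $\gamma=\exp(-\int_t^T|p_\pm|)$. By (A1) we have $|p_\pm|\geq2$ on $[2,g-1]$, and therefore
\begin{equation}\label{eq:gamma}
\gamma\leq\bar\gamma(t):=\min\big(1,e^{-2(g-3-t)}\big),\qquad\int_0^T\bar\gamma^2\,dt\leq5 .
\end{equation}

For the old carriers, let $U^0_k$ be the solution of \eqref{eq:free} with the exact speeds $v_k=\eta_k$. These differ from $\pm1$ by at most $2\mu$. By \eqref{eq:explicit} and (A2) we have $U^0_k=O(1)$ and
\begin{equation}\label{eq:frozen}
U^0_k(t,x)-F_k(t,0)=O(\mu^{1/2})\qquad\text{on }S_+\cup S_- .
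\end{equation}

For $0\leq\sigma\leq1$ let $Z_\pm(t,\sigma)$ be the solution of \eqref{eq:ode} with initial value $\sigma z_\pm(0)$. Condition (A3) gives $|Z_\pm|\leq1.6L\gamma$. Hence the functions
\begin{equation}\label{eq:AB}
A=L^{-1}Z_+(T,\chi_{Dg}),\qquad B=L^{-1}Z_-(T,\chi_{Dg})
\end{equation}
satisfy the assumptions of Lemma \ref{lem:chirp} with $Dg$ in place of $g$. With the phase $\varphi$ given by that lemma, we define
\[
U^0_{a'_\pm}=e^{\pm i\varphi(t'-x')}Z_+\big(t,\chi_{Dg}(t'-x')\big),\qquad U^0_{b'_\pm}=Z_-\big(t,\chi_{Dg}(t'+x')\big).
\]
The functions $Y_\pm=U^0_{a'_\pm}$ are supported in $S_+$ and solve
\begin{equation}\label{eq:newsystem}
i(\partial_t+v_+\partial_x)Y_\pm=\big(2\rho+|Y_\pm|^2+2|Y_\mp|^2\big)Y_\pm+p_+\bar Y_\mp .
\end{equation}
The same holds for $U^0_{b'_\pm}$ with $S_-$, $v_-$ and $p_-$. We put $U_k^0=0$ if $k$ is not a carrier.

\begin{lemma}\label{lem:linear}
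We have $U_k^0=O(\gamma)$ for the new carriers. Moreover, the following hold for every constant $h>0$.
\begin{enumerate}
\item Let $V$ solve the linearization of \eqref{eq:free}, with $v_k=\eta_k$, at $U^0$, with source $H$ and $V(0)=0$. If $H=O(h)$, then $V=O(h)$. If in addition $H$ is thin, then $V=O(\mu h)$.
\item Let $V$ solve the linearization of \eqref{eq:newsystem} at $U^0$, with a source $H=O(h\gamma)$ supported in $S_+$ and $V(0)=0$. Then $V$ is supported in $S_+$ and $V=O(h\gamma)$. The same holds for $S_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) With $q_k=\operatorname{Re}(\bar U^0_kV_k)$ the system reads
\begin{equation}\label{eq:linold}
i(\partial_t+\eta_k\partial_x)V_k=\Phi_kV_k+\Big(4\sum_lq_l-2q_k\Big)U^0_k+H_k .
\end{equation}
It implies $(\partial_t+\eta_k\partial_x)q_k=\operatorname{Im}(\bar U^0_kH_k)$. So we obtain first $q_k$ and then $V_k$ by integrating along lines of speed $\eta_k$, for a time of at most $3g$. The integrating factor in \eqref{eq:linold} has modulus one and is $O(1)$. Such a line spends a time of at most $C\mu g$ in $S_+\cup S_-$. Both bounds follow, and derivatives are estimated by differentiating under the integrals.

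(2) The term $2\rho V$ does not affect $|V|$. Along lines of speed $v_+$ we thus have
\[
\frac d{dt}|V|\leq\big(|p_+|+C\gamma^2\big)|V|+|H| .
\]
By \eqref{eq:gamma} this yields, for arbitrary initial values,
\[
\frac{|V(t)|}{\gamma(t)}\leq C\frac{|V(0)|}{\gamma(0)}+C\int_0^t\frac{|H|}\gamma\,ds .
\]
The coefficients $\rho$ and $p_+$ do not depend on $x$. Hence $(\mu\partial_x)^nY$ solves the linearized system with a source that is cubic in derivatives of lower order, and its initial value is at most $C\gamma(0)$. By induction on $n$ it is bounded by $C\gamma$. The same induction then applies to $(\mu\partial_x)^nV$. Time derivatives are read off from the equations.
\end{proof}

\subsection{Correctors}

The residual of a finite sum $U=\sum_kU_k(t,x)e_k$ is $\sum_kR_ke_k$, where
\begin{equation}\label{eq:residual}
R_k=\big(i\partial_t+i\eta_k\partial_x+d(k)\big)U_k-\sum_{k_1-k_2+k_3=k}U_{k_1}\bar U_{k_2}U_{k_3}.
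\end{equation}
Put $w_k=1$ if $k$ is old and $w_k=\gamma$ if $k$ is new.

\begin{proposition}\label{prop:wkb}
There is a smooth function $U=\sum_kU_ke_k$ on $[0,T]\times\R^2$, where $k$ runs over the combinations of length at most $C$, with the following properties.
\begin{enumerate}
\item $R_k=O(e^{-Dg})$ for all $k$.
\item $U_k-U^0_k=O(\eps w_k)$ for all $k$, and $U_k(0)=f_k$ for the old carriers.
\item $U$ is supported in the union of the four strips, and $U_k$ is thin for new $k$. At a point which lies only in the strip of the pair $c\pm h$, only frequencies $c+\alpha h$ with $\alpha$ odd occur.
\end{enumerate}
The parts of $U$ in $S_A$ and $S_B$ extend to $T\leq t\leq3g$ with the same properties.
\end{proposition}

\begin{proof}
We work up to time $3g$ and discard the strips $S_\pm$ after time $T$, when they are disjoint from the other two. For $r=1,2,\dots$ we construct $U$ satisfying (2) and
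\begin{equation}\label{eq:induction}
R_k=\begin{cases}
O(\eps^{r-1}w_k)&\text{if $k$ is not a carrier,}\\
O(\eps^{r+1})+\text{a thin term }O(\eps^{r-1})&\text{if $k$ is an old carrier,}\\
O(\eps^r\gamma)&\text{if $k$ is a new carrier.}
\end{cases}
\end{equation}
We use throughout that a product in \eqref{eq:residual} with a new factor is thin and carries a factor $\gamma$. If $k$ is new, every product has such a factor.

\emph{The case $r=1$.} Take $U=\sum_kU_k^0e_k$. The first line of \eqref{eq:induction} is clear. By Lemma \ref{lem:nonresonance}(3), the terms for an old carrier which have only old factors are those of \eqref{eq:free}. This gives the second line.

For the new carriers we use Lemma \ref{lem:nonresonance}(3) and the disjointness of $S_+$ and $S_-$. They show that \eqref{eq:residual} differs from \eqref{eq:newsystem} in only two ways. The coefficients contain $U^0_k(t,x)$ in place of $F_k(t,0)$, and the speeds differ from $v_\pm$ by $\eta_3$ or $\eta_4$, which are at most $2\mu\mu'$. By \eqref{eq:frozen} the resulting errors are $O(\mu^{1/2}\gamma)$ and $O(\mu'\gamma)$. This gives the third line.

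\emph{From $r$ to $r+1$.} We add correctors $V_k$. If $k$ is not a carrier, put $V_k=-R_k/d(k)$. For the carriers apply Lemma \ref{lem:linear} with $H=-R$. Since $|d(k)|\geq(\eps\mu)^{-1}$ and $\mu\leq\eps^3$, we get
\[
V_k=O(\mu\eps^rw_k),\qquad V_k=O(\eps^{r+1}),\qquad V_k=O(\eps^r\gamma)
\]
in the three cases of \eqref{eq:induction}. In particular (2) persists. We now estimate the new residual.

If $k$ is not a carrier, it consists of $i(\partial_t+\eta_k\partial_x)V_k$ and of products containing a corrector. All of these are $O(\eps^rw_k)$.

Let $k$ be an old carrier. Products containing a corrector and a new factor are thin and $O(\eps^r)$. Among the products of old factors, those with one carrier corrector and two factors from $U^0$ have been removed by \eqref{eq:linold}. Each remaining product contains either a corrector of size $O(\mu\eps^r)$, or a corrector of size $O(\eps^{r+1})$ together with a factor $O(\eps)$. These products are $O(\eps^{r+2})$.

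Let $k$ be a new carrier. Products containing the corrector of an old carrier or of a non-carrier are $O(\eps^{r+1}\gamma)$. The same is true for products of the corrector of a new carrier with a factor $O(\eps)$. The other terms have been removed by the linearization of \eqref{eq:newsystem}, up to the two differences described for $r=1$. These contribute $O(\mu^{1/2}\eps^r\gamma)=O(\eps^{r+1}\gamma)$. This proves \eqref{eq:induction} for $r+1$.

We stop at $r=D^2N+1$, which gives (1). Each step at most triples the length of the combinations, so all of them lie in $\Lambda$.

\emph{Supports.} Let $S_A^\delta=\{1-\delta\leq t-x\leq g+\delta\}$ and $S_B^\delta=\{1-\delta\leq t+x\leq g+\delta\}$, and use these as the strips of the old pairs. We claim that in each step the following holds for some $\delta\leq C\mu g$. At every point, only combinations of those carriers occur whose strips contain the point.

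For $U^0$ this holds with $\delta=0$. The property passes from $U$ to $R$, and hence to the correctors of the non-carriers. The coefficients $\alpha_3,\alpha_4$ in the proof of Lemma \ref{lem:nonresonance} show that a new carrier is not a combination of the carriers of the other three pairs. So its residual and its corrector are supported in its own strip.

Comparing coefficients also shows that the residual of $a_\pm$ is supported in the union of $S_A^\delta$ and $S_B^\delta\cap(S_+\cup S_-)$. As $|x|\leq C\mu g$ on $S_\pm$, this union lies in $S_A^{\delta+C\mu g}$. Integrating \eqref{eq:linold} along lines of speed $1\pm\eta_2$ increases $\delta$ by at most $C\mu g$. The same argument applies to $b_\pm$. This proves the claim, and (3) follows since $C\mu g<1/8$.
\end{proof}

\subsection{The next collision}

Assume now that $(N',Dg,\mu,\mu',\mu'',\mu''')$ is also a parameter set, for some $N'\in\{N,N+1\}$ and some $\mu'''$. Let $U^{\mathrm{out}}$ be the part of $U$ in $S_+\cup S_-$ for $T-1/2\leq t\leq T$, written in the variables \eqref{eq:coordinates}.

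\begin{proposition}\label{prop:next}
In the variables \eqref{eq:coordinates}, the pairs $a'_\pm,b'_\pm$ are admissible for the new parameter set. They have admissible envelopes such that the function $U'$ which Proposition \ref{prop:wkb} gives for this new collision satisfies
\[
\big\|(\mu'\partial_{x'})^n\big(U'_k-U_k^{\mathrm{out}}\big)\big|_{t'=0}\big\|_{L^\infty}\leq Cg^Ce^{-Dg}\qquad\text{for all $k$ and $n$.}
\]
\end{proposition}

\begin{proof}
\emph{Frequencies.} The change of variables acts on frequencies by
\[
(\xi,\eta)\mapsto\Big(\frac{\eta_1}{2L^2}\Big(\xi-\frac{\xi_2}2\Big),\ \frac2{\eta_1}\Big(\eta-\frac{\eta_2}2\Big)\Big).
\]
It multiplies each amplitude by $L^{-1}$ and by a constant of modulus one. The midpoints $c_\pm$ go to $\pm(\zeta',1)$ with $\zeta'=\xi_1\eta_1/(4L^2)$. The numbers $\eta_3,\eta_4$ go to those in \eqref{eq:neweta}, and the products $\xi_3\eta_3,\xi_4\eta_4$ are divided by $L^2$. Put $\kappa'=\xi_2/(2L^2)$. Then
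\[
\frac1{\mu\mu'}\leq\frac{\kappa}{8L^2\mu'}\leq\kappa'\leq\frac\kappa{\mu'}\leq(\mu')^{-2}.
\]
Together with \eqref{eq:dc} this verifies Definition \ref{def:frequencies}.

\emph{Envelopes.} At $t'=0$ the amplitudes of the four carriers in $U^{\mathrm{out}}$ have all $x'$-derivatives bounded by $Cg^C$. Up to constant phases, they differ by at most $Cg^C\eps$ from $(e^{\pm i\varphi}A)(-x')$ and $B(x')$, with $A,B$ from \eqref{eq:AB}. We obtain the new envelopes by applying to them the operator $\mathcal S$ of the new parameter set. Then (A2) holds. By \eqref{eq:smoothing} with $M=D^2N$, this changes them by at most $Cg^Ce^{-Dg}$ in every $C^n$. Lemma \ref{lem:chirp} now gives (A1) and (A3).

\emph{Matching.} At $t'=0$ the four strips of $U'$ are disjoint. By \eqref{eq:gamma}, the amplitudes in its two thin strips are $O(e^{-2Dg})$. It remains to compare the part of $U'$ in its strip $S_A$ with the part of $U^{\mathrm{out}}$ in $S_+$. The other pair is treated in the same way.

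Both parts contain only frequencies $c+\alpha h$, with $\alpha$ odd, of the same pair. The amplitudes of both are $O(1)$ and their residuals are $O(e^{-Dg})$. Since $\mu'\leq\mu$, this also holds with $\mu'\partial_{t',x'}$ in the definition of $O$. Let $V_\alpha$ be the differences of the amplitudes, and put
\[
J_n=\max_\alpha\max_{|\beta|\leq n}\big\|(\mu'\partial_{t',x'})^\beta V_\alpha\big|_{t'=0}\big\|_{L^\infty},
\]
where time derivatives are one-sided. We subtract the two equations \eqref{eq:residual}. The difference of the cubic terms has scaled derivatives up to order $n$ bounded by $Cg^CJ_n$.

For $|\alpha|\geq3$ we divide by $d(c+\alpha h)$, which has modulus at least $(\mu\mu')^{-1}$. This bounds the scaled derivatives of $V_\alpha$ up to order $n$ by $Cg^C(e^{-Dg}+\mu J_{n+1})$. For $\alpha=\pm1$, the pure $x'$-derivatives are at most $Cg^Ce^{-Dg}$ by the choice of the envelopes. Using the equation to remove one time derivative after the other, we get the bound $Cg^C(e^{-Dg}+\mu'J_n)$. Altogether,
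\[
J_n\leq Cg^C\big(e^{-Dg}+\mu J_{n+1}\big).
\]
We iterate this $D^2N$ times and use $J_{n+D^2N}\leq Cg^C$ to obtain $J_n\leq Cg^Ce^{-Dg}$.
\end{proof}

\section{Blow-up in Finite Time}\label{sec:blowup}

\subsection{The sequence of collisions}

Let $\Gamma$ be a dense subgroup of $\R$ which contains $1$. No constant below depends on $\Gamma$. Put
\[
g_j=D^jg_*(1),\qquad\mu_j=e^{-g_j/N_j}\qquad(j\geq-1).
\]
Here $N_{-1}=N_0=1$. For $j\geq0$ we set $N_{j+1}=N_j+1$ if $g_{j+1}\geq g_*(N_j+1)$, and $N_{j+1}=N_j$ otherwise. Then $N_j\to\infty$, and for each $j\geq0$,
\[
(N_j,g_j,\mu_{j-1},\mu_j,\mu_{j+1},\mu_{j+2})
\]
is a parameter set with $g_j\geq g_*(N_j)$. Note also that $(2L^2)^j\leq g_j^C$.

For collision number $0$ we take $\zeta=0$, $\eta_1,\eta_2\in\Gamma$ and $\xi_1\eta_1=\xi_2\eta_2=(\mu_{-1}\mu_0)^{-1}$. Admissible envelopes are obtained from Lemma \ref{lem:chirp} with $A=B=1.5\chi_{g_0}$, followed by an application of $\mathcal S$. Proposition \ref{prop:next} then produces collisions number $1,2,\dots$, each in its own variables. We call the variables of collision $0$ the \emph{original variables}. By density we can choose $\eta_3,\eta_4$ in \eqref{eq:neweta} so that the original $y$-frequencies of $a'_+$ and $b'_+$ lie in $\Gamma$. By \eqref{eq:resonances}, all original $y$-frequencies then lie in $\Gamma$.

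Let $U^{(j)}$ be the approximate solution of collision $j$, written in the original variables. It is defined on $[t_j,t_{j+1}]$, where
\begin{equation}\label{eq:times}
t_0=0,\qquad t_{j+1}-t_j=L^{-2j}(g_j+1),\qquad T^*=\lim_{j\to\infty}t_j<\infty .
\end{equation}
Since $L\geq2D$, we have $T^*-t_{j+1}\leq L^{-2j}g_j$. So the parts of $U^{(j)}$ in $S_A$ and $S_B$ are defined on $[t_{j+1},T^*]$. We call them the \emph{outgoing trains} of collision $j$. Let $\Delta_j$ be the difference between $U^{(j+1)}(t_{j+1})$ and the part of $U^{(j)}(t_{j+1})$ in $S_+\cup S_-$.

Let $Q_j$ be the set where $t_j\leq t\leq T^*$ and where $|x|\leq3g_j$ in the variables of collision $j$. It contains the supports of $U^{(j)}$ and of its outgoing trains. By \eqref{eq:coordinates},
\begin{equation}\label{eq:nested}
Q_{j+1}\subset\{|x|\leq1/2\}\qquad\text{in the variables of collision }j.
\end{equation}
Thus the $Q_j$ are nested, and they shrink to a point $(T^*,x^*)$. All our functions are supported in $|x|\leq3g_0$, and we extend them periodically with period $P=10g_0$.

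An outgoing train has the form $W=\sum_\alpha W_\alpha$, where $W_\alpha$ has the $y$-frequency of $c+\alpha h$. For such functions we use the weighted norm
\[
[W]_{m,\lambda}=\sum_\alpha e^{|\alpha|}\|W_\alpha\|_{m,\lambda}.
\]
It satisfies $[W\bar W'W'']_{m,\lambda}\leq[W]_{m,\lambda}[W']_{m,\lambda}[W'']_{m,\lambda}$.

\begin{lemma}\label{lem:norms}
For each $m$ there is $\delta_m\in(0,1]$ such that the following hold for all $j\geq0$, with $\lambda_j=\delta_m\mu_{j+3}^3$.
\begin{enumerate}
\item $\|U^{(j)}\|_{m,\lambda_j}\leq L^j(9+7L\bar\gamma)$, with $\bar\gamma$ from \eqref{eq:gamma} in the time variable of collision $j$.
\item $\Delta_j$ and the residual of $U^{(j)}$ have norm $\|\cdot\|_{m,\lambda_j}$ at most $e^{-2g_{j+1}/3}$.
\item In the norm $[\,\cdot\,]_{m,\lambda_j}$, each outgoing train of collision $j$ is at most $12L^j$, and its residual is at most $e^{-2g_{j+1}/3}$.
\end{enumerate}
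\end{lemma}

\begin{proof}
For $m=0$ the bounds follow, with room to spare, from Propositions \ref{prop:wkb} and \ref{prop:next}. Here we use that $|U^0_k|\leq2$ for the old carriers and $|U_k^0|\leq1.6L\gamma$ for the new ones, and that $4e<11$.

The variable $x$ of collision $j$ is the original one dilated by a factor of at most $\prod_{i<j}2L^2/\mu_i\leq\mu_j^{-1}$. In the variables of collision $j$, all $x$-frequencies are at most $C\xi_4\leq C\mu_{j+2}^{-5/3}$. Adding the Galilean shifts of the earlier collisions, we see that the original spatial frequencies of collision $j$ are at most $\mu_{j+2}^{-2}$. Hence, for each term $U_ke_k$ of collision $j$ or $j+1$, every application of $\lambda_j\partial_x$ or $\lambda_j\partial_y$ gains a factor $\delta_m\mu_j$ relative to its $O$-bound. The same holds for the terms of the residuals and of $\Delta_j$.

So the derivatives of order $1\leq|\beta|\leq m$ contribute at most $\delta_m\mu_jCg_j^C$ times the $O$-bounds, with $C$ depending on $m$ and $N_j$. If $m\leq N_j$, this is as small as we need by the choice of $g_*$. For fixed $m$ there are only finitely many $j$ with $N_j<m$, and for these we choose $\delta_m$ small.
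\end{proof}

\subsection{The outgoing trains}

The residual of an outgoing train is small enough for its own collision, but not for the later ones. We improve it by a Galerkin approximation whose order grows in time. This keeps the speed of propagation small.

\begin{lemma}\label{lem:trains}
For each outgoing train of collision $j$ there is a function $W$ on $[t_{j+1},T^*)$ which agrees with it at time $t_{j+1}$ and has the following properties for all $m$.
\begin{enumerate}
\item $\|W\|_{m,\lambda_j}\leq13L^j$.
\item On $[t_i,t_{i+1}]$, $i>j$, the residual of $W$ has norm $\|\cdot\|_{m,\lambda_j}$ at most $(13L^j)^3e^{-g_{i+1}}$.
\item In the variables of collision $j$, $W$ is supported in $3/4\leq x\leq3g_j$ for the train in $S_A$, and in $3/4\leq-x\leq3g_j$ for the train in $S_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_i$ be the projection onto the terms $W_\alpha$ with $|\alpha|\leq g_{i+1}$. We solve successively
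\[
iW_t+W_{xy}=\Pi_i(|W|^2W)\qquad\text{on }[t_i,t_{i+1}],\quad i>j .
\]
The cubic term of the outgoing train contains only $|\alpha|\leq C\leq g_j$. So the train solves these equations up to its own residual. As long as $[W]_{m,\lambda_j}\leq13L^j$, Gronwall's inequality on an interval of length at most $L^{-2j}g_j$ bounds the distance of $W$ from the train, in the weighted norm, by
\[
g_j\,e^{-2g_{j+1}/3}\,e^{3\cdot13^2g_j}<1 .
\]
Hence $W$ exists up to $T^*$ and $[W]_{m,\lambda_j}\leq13L^j$. This gives (1). It also gives (2), because the residual is $-(1-\Pi_i)(|W|^2W)$.

On $[t_i,t_{i+1}]$ the equation for $W$ is a finite semilinear hyperbolic system in $(t,x)$. In the variables of collision $j$, its speeds differ from $1$, respectively $-1$, by at most $2\mu_jg_{i+1}$. The support therefore leaves $S_A$, respectively $S_B$, by a distance of at most
\[
\sum_{i>j}2\mu_jg_{i+1}(g_i+1)L^{-2(i-j)}\leq C\mu_jg_j^2\leq\tfrac18,
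\]
where we used $L\geq2D$. This proves (3).
\end{proof}

\subsection{The exact solution}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a dense subgroup of $\R$ and $P=2\pi$. Let $1/2<\theta<1$, $m_0\in\N$ and $\delta>0$. Then there are $u_0\in X^\infty$ with $\|u_0\|_{m_0,1}\leq\delta$ and a time $T^*<\infty$ such that the solution of \eqref{eq:HNLS} lies in $C([0,T^*),X^m)$ for all $m$ and, for some $C\geq1$,
\[
C^{-1}(T^*-t)^{-\theta}\leq\|u(t)\|_{L^\infty(\R^2)}\leq C(T^*-t)^{-\theta}\qquad(0\leq t<T^*).
\]
Moreover, there is $x^*$ such that $u$ is bounded on each set of positive distance from the null lines $x\in x^*+2\pi\Z$.
\end{theorem}

\begin{proof}
Put $s=\theta/(2\theta-1)>1$ and $L=D^s$, with $D\geq10^4$ so large that $L\geq2D$. We first treat the case $1\in\Gamma$, $P=10g_0$, without the smallness condition.

On $[t_j,t_{j+1})$ let $U$ be the sum of $U^{(j)}$ and of the $2j$ functions which Lemma \ref{lem:trains} gives for the collisions $0,\dots,j-1$. By \eqref{eq:nested} and Lemma \ref{lem:trains}(3) the summands have disjoint supports. So the residual of $U$ is the sum of their residuals. The jump of $U$ at $t_{j+1}$ is $\Delta_j$.

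Fix $m$ and $n$, and define $\nu$ and $K$ as in Lemma \ref{lem:stability}, using the norm $\|\cdot\|_{m,\lambda_n}$. Let $j\leq n$, so that $\lambda_n\leq\lambda_j$. Lemmas \ref{lem:norms} and \ref{lem:trains} give
\[
\nu((t_j,t_{j+1}])\leq e^{-g_{j+1}/2}\leq e^{-5000g_j}.
\]
Since $26\sum_{i<j}L^i\leq L^j$, they also give
\begin{equation}\label{eq:size}
\|U\|_{m,\lambda_n}+1\leq L^j(11+7L\bar\gamma)\qquad\text{on }[t_j,t_{j+1}).
\end{equation}
By \eqref{eq:gamma} and \eqref{eq:times},
\[
K(t_{j+1})\leq3\sum_{i=0}^j\big(242(g_i+1)+490L^2\big)\leq1000g_j .
\]

Let $u^n$ be the solution with $u^n(t_{n+1})=U(t_{n+1})$. By Lemma \ref{lem:stability} it exists on $[0,t_{n+1}]$, and
\begin{equation}\label{eq:close}
\|u^n-U\|_{m,\lambda_n}\leq\sum_{j\geq0}e^{-4000g_j}\leq\tfrac14,\qquad\|u^n(t_n)-U(t_n)\|_{m,\lambda_n}\leq e^{-4000g_n}.
\end{equation}
For $n\geq1$ we have $u^{n-1}(t_n)=U(t_n)$, and both $u^n$ and $u^{n-1}$ stay within distance one of $U$. Gronwall's inequality therefore gives
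\[
\sup_{[0,t_n]}\|u^n-u^{n-1}\|_{m,1}\leq\lambda_n^{-m}e^{-3000g_n}.
\]
Because $N_n\to\infty$, we have $\log(1/\lambda_n)=o(g_n)$. So the right-hand side is summable for every $m$. Hence $u^n$ converges in $C([0,t],X^m)$, for all $m$ and all $t<T^*$, to a solution $u$. It satisfies $\|u(0)\|_{m,1}\leq C_m$, with constants that do not depend on $\Gamma$.

Let $t\in[t_j,t_{j+1})$. Consider the coefficient of $U(t)$ at the $y$-frequency of the carrier $a_+$ of collision $j$. By Lemma \ref{lem:nonresonance}(1), (A1) and Proposition \ref{prop:wkb}(2), its supremum is at least $\frac34L^j$. From \eqref{eq:sup}, \eqref{eq:size} and \eqref{eq:close} we conclude that
\[
\tfrac12L^j\leq\|u(t)\|_{L^\infty}\leq\|u(t)\|\leq(11+7L)L^j .
\]
By \eqref{eq:times}, $T^*-t$ is comparable to $(D/L^2)^j=L^{-j/\theta}$. This gives the rate. A set of positive distance from the lines $x\in x^*+P\Z$ meets only finitely many of the $Q_j$. Hence $U$ and $u$ are bounded on such a set.

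Finally let $\Gamma$ be any dense subgroup. Choose a small positive $\sigma\in\Gamma$, and let $\tilde u$ be the solution constructed above for the group $\sigma^{-1}\Gamma$. With $b=10g_0/(2\pi)$ put
\[
u(t,x,y)=\sqrt{b\sigma}\;\tilde u(b\sigma t,bx,\sigma y).
\]
This solution has period $2\pi$ in $x$ and $y$-frequencies in $\Gamma$. Its initial value satisfies $\|u(0)\|_{m_0,1}\leq\sqrt{b\sigma}\,b^{m_0}C_{m_0}$, which is at most $\delta$ if $\sigma$ is small.
\end{proof}

\begin{corollary}
The equation \eqref{eq:HNLS} is not globally wellposed in $M^s_{\infty,1}(\R^2)$ for any $s\geq0$.
\end{corollary}

\begin{proof}
We use two standard facts, see \cite{BO}: the space $M_{\infty,1}$ is a Banach algebra contained in $L^\infty$, and $C_b^m\subset M^s_{\infty,1}$ for $m>s+2$. On each unit square the symbol $e^{-it\xi\eta}$ equals a translate of itself times a linear phase. So the linear flow is bounded on $M_{\infty,1}$, locally uniformly in time. By Gronwall's inequality, solutions in $L^\infty_tM_{\infty,1}$ are unique. A solution in this class with the data of Theorem \ref{thm:main} thus agrees with $u$, and it cannot exist up to time $T^*$.
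\end{proof}

\begin{remark}
The choice $\Gamma=\Z+\omega\Z$, with $\omega$ irrational, gives quasi-periodic data, and $\Gamma=\mathbb Q$ gives limit periodic data. If $\omega$ is Diophantine, for example $\omega=\sqrt2$, one can arrange that $u_0(x,y)=f(x,y,\omega y)$ with $f\in C^\infty(\T^3)$. Indeed, the new $y$-frequencies of collision $j$ are chosen in bounded intervals of length at least $e^{-o(g_j)}$. So they can be taken of the form $q_1+q_2\omega$ with $|q|\leq e^{o(g_j)}$. The proof then applies with $\partial_y$ replaced in the norms by the multipliers $iq_1$ and $iq_2$, after decreasing $\lambda_j$ by a factor $e^{-o(g_j)}$.
\end{remark}

\begin{remark}
By the local theory, every solution which blows up in $X^0$ at time $T^*$ satisfies $\|u(t)\|\geq c(T^*-t)^{-1/2}$. For our solutions $\|u(t)\|$ is comparable to $\|u(t)\|_{L^\infty}$. So the exponent $1/2$ in this lower bound cannot be increased.
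\end{remark}

\begin{thebibliography}{99}

\bibitem{BO} \'A. B\'enyi and K. A. Okoudjou. Local well-posedness of nonlinear dispersive equations on modulation spaces. \emph{Bull. Lond. Math. Soc.} 41 (2009).

\bibitem{BPSS} J. L. Bona, G. Ponce, J.-C. Saut, and C. Sparber. Dispersive blow-up for nonlinear Schr\"odinger equations revisited. \emph{J. Math. Pures Appl.} 102 (2014).

\bibitem{CDS1} R. Carles, E. Dumas, and C. Sparber. Multiphase weakly nonlinear geometric optics for Schr\"odinger equations. arXiv:0902.2468.

\bibitem{CDS2} R. Carles, E. Dumas, and C. Sparber. Geometric optics and instability for NLS and Davey--Stewartson models. arXiv:1006.4701.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. \emph{Invent. Math.} 181 (2010).

\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa. Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force. Preprint, 2023.

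\bibitem{CF} S. Correia and M. Figueira. Some $L^\infty$ solutions of the hyperbolic nonlinear Schr\"odinger equation and their stability. arXiv:1510.08745.

\bibitem{DFZ} Y. Deng, C. Fan, and Z. Zhao. Sharp $L^4$ Strichartz estimate for hyperbolic Schr\"odinger equation on $\R\times\T$. arXiv:2511.15157.

\bibitem{GS} J.-M. Ghidaglia and J.-C. Saut. Nonelliptic Schr\"odinger equations. \emph{J. Nonlinear Sci.} 3 (1993).

\bibitem{KNZ} P. G. Kevrekidis, A. R. Nahmod, and C. Zeng. Radial standing and self-similar waves for the hyperbolic cubic NLS in 2D. arXiv:1102.2374.

\bibitem{KM} E. Khain and B. Meerson. Parametric autoresonance. \emph{Phys. Rev. E} 64 (2001).

\bibitem{K} F. Klaus. Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$. arXiv:2609.29147.

\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu, and S. Zhang. Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions. arXiv:2609.23324.

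\bibitem{LSW} R. Liang, S. Shen, and Y. Wang. Sharp Strichartz estimates on quadratic irrational tori. arXiv:2609.21069.

\bibitem{M} F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{O} T. Oh. On nonlinear Schr\"odinger equations with almost periodic initial data. arXiv:1405.7330.

\bibitem{SW} J.-C. Saut and Y. Wang. On the hyperbolic nonlinear Schr\"odinger equations. \emph{Adv. Contin. Discrete Models} (2024).

\bibitem{ShW} S. Shen and Y. Wang. Norm inflation for the cubic hyperbolic NLS on $\T^2$. arXiv:2606.19309.

\bibitem{T} T. Tao. Finite time blowup for an averaged three-dimensional Navier--Stokes equation. \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{W} Y. Wang. Periodic cubic hyperbolic Schr\"odinger equation on $\T^2$. \emph{J. Funct. Anal.} 265 (2013).

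\bibitem{Z} V. E. Zakharov. Stability of periodic waves of finite amplitude on the surface of a deep fluid. \emph{J. Appl. Mech. Tech. Phys.} 9 (1968).

\end{thebibliography}

\end{document}
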